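# Sharp estimates for functions of the sub-Laplacian on stratified groups of higher step

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\mathcal L$ be a sub-Laplacian on a stratified group of topological dimension $d$. We prove that the sharp order of smoothness in the Mihlin–Hörmander theorem for $\mathcal L$ is $d/2$ on a class of groups of arbitrary step, which contains all model filiform groups and all jet groups. On the Cartan group the sharp order is $3$, and this completes its determination in dimension at most five. We also show that the wave equation on the Engel group loses more than $(d-1)/2$ derivatives in $L^1$, contrary to a conjecture proposed by A. Martini and D. Müller.

## 1. Introduction

Our aim is to find the exact amount of smoothness that the Mihlin–Hörmander theorem requires on a family of stratified groups of arbitrarily high step.

Let $G$ be a stratified group with Lie algebra $\mathfrak g=\mathfrak g_1\oplus\dots\oplus\mathfrak g_r$. Its topological and homogeneous dimensions are $d=\dim\mathfrak g$ and $Q=\sum_j j\dim\mathfrak g_j$. A basis $\{X_i\}$ of $\mathfrak g_1$ defines the left invariant sub-Laplacian $\mathcal L=-\sum X_i^2$, and we put $\mathcal D=\sqrt{\mathcal L}$. Fix a smooth even function $\varphi$, supported in $\{1/2\le|\lambda|\le2\}$, whose dyadic dilates sum to $1$ away from $0$. For an even function $m$ and $J>1/2$ set
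$$\|m\|_{\mathrm{Horm}(J)}=\sup_{t>0}\|\varphi\,m(t\,\cdot)\|_{H^J(\mathbb R)}.$$
The *multiplier threshold* $\varsigma(\mathcal L)$ is the infimum of those $J$ for which
$$\|m(\mathcal D)\|_{p\to p}\le C_p\,\|m\|_{\mathrm{Horm}(J)}\tag{1.1}$$
for all $m$ and all $p$ in $(1,\infty)$.

Christ [Ch] and Mauceri and Meda [MaMe] proved that $\varsigma(\mathcal L)\le Q/2$. Hebisch [He] and Müller and Stein [MS] discovered that $\varsigma(\mathcal L)=d/2$ on Heisenberg groups. This equality is now known for many groups of step two [Ma], including all those with $d\le7$ [MM1]. Martini, Müller and Nicolussi Golo [MMN, Thm 1.1] showed that
$$\varsigma(\mathcal L)\ge d/2\tag{1.2}$$
in every step, and asked whether their necessary conditions are sufficient. Beyond step two there are sharp theorems for Grushin operators [DM]. On groups, Han and Yang [HY] recently obtained $\varsigma(\mathcal L)=2$ for the Engel group, which has step three, by a close study of quartic oscillators. We know of no group of step at least four for which the threshold has been found.

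Our main result, Theorem 3.3, says that $\varsigma(\mathcal L)=d/2$ for every sub-Laplacian on $G$ provided that $\mathfrak g$ has an abelian ideal $\mathfrak a$ with
$$[X,\mathfrak a]=[\mathfrak g,\mathfrak g]\qquad\forall X\in\mathfrak g\setminus\mathfrak a.\tag{1.3}$$
There is no restriction on the step or on the number of generators. The Cartan group, for which $d=5$ and $Q=10$, does not satisfy (1.3), but the method is sharp there too. Theorem 4.2 gives $\varsigma(\mathcal L)=3$. As a consequence the threshold is determined whenever $d\le5$.

The *wave threshold* $\varsigma_w(\mathcal L)$ is the infimum of those $\delta$ for which $\|\chi(\mathcal D)e^{iR\mathcal D}\|_{1\to1}\le C_\chi R^\delta$ for all $R\ge1$ and all $\chi$ in $C_c^\infty(0,\infty)$. Martini and Müller [MM2] proved that $\varsigma_w(\mathcal L)=(d-1)/2$ on Métivier groups. In [MM2, §1.1] they suggested the conjecture that this holds at least whenever $\varsigma(\mathcal L)=d/2$. Theorem 5.3 disproves it: on the Engel group $\varsigma_w(\mathcal L)\ge5/3>3/2$. We do not determine the exact wave threshold, and we do not treat endpoint smoothness.

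The method for the upper bounds comes from Mauceri, Meda and Vallarino [MMV], who worked on manifolds whose curvature is too weakly controlled for a parametrix construction. Building on [CGT] and [CS], they synthesise the multiplier from waves and apply Schwarz's inequality on the region that each wave can reach. Their $L^2$ bounds come from ultracontractivity, after any operator acting on the kernel has been commuted past the multiplier. This scheme suits groups of high step, where no explicit formulae are available. Applied with balls, however, it gives only $Q/2$.

The additional observation here is that a wave whose frequency along $\mathfrak a$ is localised cannot reach most of the ball. A potential barrier confines it in the variables transverse to $\mathfrak a$, and this confinement lowers its speed in the higher layers. Related localisations are used in step two by Niedorf [N], and the weighted Plancherel estimate below follows the pattern of [Ch, He]. The upper bounds need no information on individual eigenvalues or eigenfunctions.

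The letter $C$ denotes positive constants whose value may change at each occurrence.

## 2. Notation and auxiliary results

Write $|g|$ for the Carnot–Carathéodory distance from $g$ to the identity, and $\nabla$ for the horizontal gradient. The ball $B_R=\{|g|\le R\}$ has measure $CR^Q$. Define $k_F$ by $F(\mathcal D)f=f*k_F$. If $F$ is an even Schwartz function, then $k_F$ is a Schwartz function [Hu]. The kernel of $\cos(t\mathcal D)$ is supported in $B_{|t|}$ [Me].

Fix an even function $\Phi\ne0$ such that $\widehat\Phi$ is nonnegative and lies in $C_c^\infty(-1/2,1/2)$. Then $\Phi>0$ on $[-2,2]$, and $\kappa=k_\Phi$ is smooth and supported in $B_1$.

For $R\ge1$ let $\mathcal E_R$ be the space of even $F$ in $L^2(\mathbb R)$ with $\widehat F$ supported in $[-R,R]$. For such $F$
$$F(\mathcal D)=\frac1{2\pi}\int_{-R}^R\widehat F(t)\cos(t\mathcal D)\,dt,\qquad\|\widehat F\|_1\le CR^{1/2}\|F\|_2.\tag{2.1}$$
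In particular $F(\mathcal D)\kappa$ is supported in $B_{2R}$.

Subsection 2.1 provides the $L^2$ bounds that we need. Subsections 2.2 and 2.3 provide the tools for locating a wave.

### 2.1. Weighted estimates for kernels

Let $\mathfrak z\subset[\mathfrak g,\mathfrak g]$ be a dilation invariant abelian ideal. Choose linear coordinates $\xi^1,\dots,\xi^q$ on $\mathfrak z^*$, homogeneous of degrees $e_1,\dots,e_q$. A function $\omega$ on $\mathfrak z^*$ defines a Fourier multiplier $\omega(\mathbf Z)$ along the cosets $\exp(\mathfrak z)g$. It is a function of left translations, so it commutes with every function of $\mathcal D$.

**Lemma 2.1.** *Let $0\le\gamma<1/2$. For all bounded $F$ in $L^2(\mathbb R)$ we have $\|F(\mathcal D)\kappa\|_2\le C\|F\|_2$. If $|\omega|\le1$ and $\omega$ is supported in $\{|\xi^i|\le\alpha_i\ \forall i\}$, then*
$$\|\omega(\mathbf Z)F(\mathcal D)\kappa\|_2\le C_\gamma\,(\alpha_1\cdots\alpha_q)^\gamma\,\|F\|_2 .$$

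*Proof.* Put $w=\prod|\xi^i|^{-\gamma}$, and let $\mathsf p$ be the kernel of $e^{-\mathcal L}$. Since $\mathsf p$ is a Schwartz function and $2\gamma<1$, we have the weighted ultracontractive bound $\|w(\mathbf Z)\mathsf p\|_2<\infty$. If $\Psi$ is bounded and compactly supported, then
$$w(\mathbf Z)k_\Psi=\bigl(\Psi(\mathcal D)e^{\mathcal L}\bigr)\,w(\mathbf Z)\mathsf p .$$
By the spectral theorem, $\|w(\mathbf Z)k_\Psi\|_2^2=\int|\Psi|^2\,d\varpi$ for a locally finite measure $\varpi$ on $[0,\infty)$. Dilations give $\varpi([0,t])=t^{Q'}\varpi([0,1])$, where $Q'=Q-2\gamma\sum e_i\ge1$. Taking $\Psi=F\Phi\mathbf 1_{[0,N]}$ and letting $N\to\infty$, we get
$$\|w(\mathbf Z)F(\mathcal D)\kappa\|_2^2\le C\int_0^\infty|F\Phi|^2\lambda^{Q'-1}\,d\lambda\le C\|F\|_2^2 .$$
The first assertion is the case $\gamma=0$. The second follows from $|\omega|\le(\alpha_1\cdots\alpha_q)^\gamma w$. ∎

### 2.2. Potential barriers

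Let $P=P_0+\dots+P_{r-1}$ be a polynomial map from $\mathbb R^n$ to a Euclidean space, and let $K,T\ge1$. Assume that there are numbers $C_0\ge1$ and $b_j\ge0$ such that
$$C_0^{-1}b_j|s|^j\le|P_j(s)|\le C_0\,b_j|s|^j\quad\forall j,\ \forall s,\qquad\max_{j\ge1}\,b_jT^j\ge1.\tag{2.2}$$
Constants in this subsection depend only on $n$, $r$, $C_0$ and their subscripts.

**Lemma 2.2.** *There is $\rho$ in $[1,CK^2T]$ such that $|P(s)|\ge K^2$ when $\rho\le|s|\le\rho+1$.*

*Proof.* Set $\Gamma=r2^{r+1}C_0^2$ and $\rho_0=2C_0K^2T$. If $i\ne j$ and $b_ib_j\ne0$, the condition $\Gamma^{-1}\le b_i\rho^i/(b_j\rho^j)\le\Gamma$ confines $\log\rho$ to an interval of length at most $2\log\Gamma$. Hence, for some $\rho$ in $[\rho_0,\Gamma^{r^2}\rho_0]$, the largest of the numbers $b_j\rho^j$ exceeds $\Gamma$ times each of the others. Call it $M$. By (2.2), $M\ge\rho/T$. For $\rho\le|s|\le2\rho$,
$$|P(s)|\ge\frac M{C_0}-\frac{r2^rC_0M}\Gamma=\frac M{2C_0}\ge K^2.\qquad∎$$

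**Lemma 2.3.** *Let $A$ be a real polynomial vector field on $\mathbb R^n$. Put $\nabla_A=\partial_s+iA$, and let $H$ be the self-adjoint closure of $\nabla_A^*\nabla_A+|P|^2$ on $C_c^\infty(\mathbb R^n)$. If $W=CK^2T$ with $C$ large, then for every $N$ and every smooth $f$ supported in $\{|s|\le1\}$*
$$\|\mathbf 1_{\{|s|\ge W\}}\cos(t\sqrt H)f\|_2\le C_N(1+t^2)K^{-N}\bigl(\|f\|_2+\|H^Nf\|_2\bigr).$$

*Proof.* We iterate an inequality of Agmon type. Take $\rho$ from Lemma 2.2 and put $\Pi=\mathbf 1_{[0,K^2]}(H)$. Define
$$S_j=\bigl\{\bigl||s|-\rho-\tfrac12\bigr|\le\tfrac14+2^{-j-2}\bigr\},\qquad a_j=\|\mathbf 1_{S_j}\Pi\|_{2\to2}.$$
Let $0\le\psi_j\le1$ be a cutoff supported in $S_j$ and equal to $1$ on $S_{j+1}$, with $|\partial\psi_j|\le C_j$. If $v$ is a unit vector in the range of $\Pi$, then $Hv$ is in that range and has norm at most $K^2$. Integration by parts gives
$$\|\nabla_A(\psi_jv)\|_2^2+\|P\psi_jv\|_2^2=\operatorname{Re}\langle\psi_jHv,\psi_jv\rangle+\|v\,\partial\psi_j\|_2^2\le C_jK^2a_j^2 .$$
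Since $|P|\ge K^2$ on $S_0$, we get $a_{j+1}\le C_jK^{-1}a_j$. Therefore $a_j\le C_jK^{-j}$ and $\|\mathbf 1_{S_{j+1}}\nabla_A\Pi\|_{2\to2}\le C_jK^{1-j}$.

Let $0\le\chi\le1$ be radial, equal to $0$ for $|s|\le\rho+1/4$ and to $1$ for $|s|\ge\rho+3/4$, with first and second derivatives bounded by $C$. The coefficients of $[H,\chi]=-2\,\partial\chi\cdot\nabla_A-\Delta\chi$ are supported in every $S_j$. Hence $\|[H,\chi]\Pi\|_{2\to2}\le C_NK^{-N}$.

The function $z(t)=\chi\cos(t\sqrt H)\Pi f$ satisfies
$$z''+Hz=[H,\chi]\,\Pi\cos(t\sqrt H)f,\qquad z(0)=-\chi(1-\Pi)f,\qquad z'(0)=0.$$
By Duhamel's formula, $\|z(t)\|_2\le\|(1-\Pi)f\|_2+C_Nt^2K^{-N}\|f\|_2$. It remains to note that $\|(1-\Pi)f\|_2\le K^{-2N}\|H^Nf\|_2$. ∎

### 2.3. The speed of a confined wave

**Lemma 2.4.** *Let $f$ be a Schwartz function on $G$, let $v(t)=\cos(t\mathcal D)f$, and let $\zeta$ be a real polynomial. Suppose that $|\nabla\zeta|\le1/R$ on a set $S$, and that $|\nabla\zeta|\le M$ on the support of $v(t)$ for $|t|\le R$. Then, for $|t|\le R$,*
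$$\|\mathbf 1_{\{|\zeta|\ge3\}}v(t)\|_2^2\le\|\mathbf 1_{\{|\zeta|\ge1\}}f\|_2^2+CMR\,\|f\|_2\sup_{|\tau|\le R}\|\mathbf 1_{G\setminus S}\,v(\tau)\|_2 .$$

*Proof.* Since $v$ is even, we may take $t\ge0$. Put $U(t)=\int_0^tv$ and $e=|v|^2+|\nabla U|^2$. Then $\int e=\|f\|_2^2$ and $\partial_te=2\operatorname{Re}\sum X_i(\bar v\,X_iU)$. Let $\chi$ be smooth and nondecreasing, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. Then
$$\frac d{dt}\int\chi(\zeta-t/R)\,e=-\int\chi'(\zeta-t/R)\Bigl[\frac eR+2\operatorname{Re}\,(\bar v\,\nabla U\cdot\nabla\zeta)\Bigr].$$
The bracket is nonnegative on $S$, and is at least $-2M|v||\nabla U|$ elsewhere. So the right hand side is at most $CM\|f\|_2\|\mathbf 1_{G\setminus S}v(t)\|_2$. Integrate in time, and add the same estimate for $-\zeta$. ∎

## 3. Spectral multipliers on groups of arbitrary step

We first reduce the multiplier theorem to an estimate at a single scale, by Hörmander's argument [Ho1].

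**Proposition 3.1.** *Let $\delta\ge1/2$. Suppose that for every $\varepsilon>0$*
$$\|F(\mathcal D)\kappa\|_1\le C_\varepsilon R^{\delta+\varepsilon}\|F\|_2\qquad\forall F\in\mathcal E_R,\quad R=2,4,8,\dots\tag{3.1}$$
*If $J>\delta$, then $m(\mathcal D)$ is of weak type $1$ with norm at most $C\|m\|_{\mathrm{Horm}(J)}$, and (1.1) holds for $1<p<\infty$.*

*Proof.* Assume that $\|m\|_{\mathrm{Horm}(J)}=1$, and take $0<2\varepsilon<J-\delta$. Write $m_j=\varphi\,m(2^j\cdot)$ as $\Phi^2F$, where $\|F\|_{H^J}\le C$. A dyadic splitting of $\widehat F$ gives $F=\sum_RF_R$, with $F_R\in\mathcal E_R$ and $\|F_R\|_2\le CR^{-J}$. As $F_R(\mathcal D)\kappa$ is supported in $B_{2R}$, (3.1) yields
$$\int|k_{\Phi F}(g)|\,(1+|g|)^\varepsilon\,dg\le C.$$
Now $k_{m_j}=\kappa*k_{\Phi F}$ and $\|\kappa(y^{-1}\cdot)-\kappa\|_1\le C|y|$. Hence
$$\int_{|g|>2|y|}|k_{m_j}(y^{-1}g)-k_{m_j}(g)|\,dg\le C\min(|y|,|y|^{-\varepsilon}).$$
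For the kernel of $m_j(2^{-j}\mathcal D)$ the same bound holds with $2^j|y|$ in place of $|y|$ on the right, and these bounds are summable in $j$. Thus the partial sums of $m(\mathcal D)=\sum_jm_j(2^{-j}\mathcal D)$ satisfy Hörmander's integral condition uniformly. They are also uniformly bounded on $L^2$, so they are uniformly of weak type $1$ [CW, Ch. III, Thm 2.4]. We pass to the limit, and obtain (1.1) by interpolation and duality. ∎

**Definition 3.2.** A nonabelian stratified group is *confining* if its Lie algebra has an abelian ideal $\mathfrak a$ satisfying (1.3).

Any abelian ideal of codimension one satisfies (1.3). This covers the model filiform algebras, given by $[X,Y_j]=Y_{j+1}$ for $1\le j<r$. The case $r=3$ is the Engel algebra.

The jet group $J^k(\mathbb R^n,\mathbb R^l)$, of step $k+1$, has Lie algebra $\mathbb R^n\ltimes\mathfrak a$. Here $\mathfrak a$ consists of the $\mathbb R^l$-valued polynomials of degree at most $k$, and $[X,p]=\partial_Xp$. It is confining, because for $X\ne0$ the map $\partial_X$ sends $\mathfrak a$ onto the polynomials of degree at most $k-1$. Nonabelian stratified quotients of confining groups are confining as well.

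**Theorem 3.3.** *Let $\mathcal L$ be any sub-Laplacian on a confining group, and let $J>d/2$. Then*
$$\|m(\mathcal D)\|_{L^1\to L^{1,\infty}}\le C\,\|m\|_{\mathrm{Horm}(J)},$$
*and (1.1) holds for $1<p<\infty$. Consequently $\varsigma(\mathcal L)=d/2$.*

*Proof.* By (1.2) and Proposition 3.1, it suffices to prove (3.1) with $\delta=d/2$.

We begin by choosing coordinates. By (1.3), $\mathfrak a$ contains $[\mathfrak g,\mathfrak g]$. So $\mathfrak a=\bigoplus\mathfrak a_j$, where $\mathfrak a_1=\mathfrak a\cap\mathfrak g_1$ and $\mathfrak a_j=\mathfrak g_j$ for $j\ge2$. Give $\mathfrak g_1$ the inner product defined by $\mathcal L$, and let $\mathfrak v\cong\mathbb R^n$ be the orthogonal complement of $\mathfrak a_1$. Write
$$g=\exp(y)\exp(s),\qquad y=(y_1,\dots,y_r)\in\mathfrak a,\quad s\in\mathfrak v.$$
Haar measure is $dy\,ds$, and $|s|\le|g|$.

An element $Y$ of $\mathfrak a_1$ acts as the $y$-derivative in the direction $e^{\operatorname{ad}s}Y$. An element of $\mathfrak v$ acts as the corresponding $s$-derivative plus a $y$-derivative whose coefficients are polynomials in $s$ alone. By homogeneity,
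$$|\nabla y_j|\le C|s|^{j-1}.\tag{3.2}$$
The Fourier transform in $y$, with dual variable $\xi=(\xi_1,\dots,\xi_r)$, turns $\mathcal L$ into a direct integral of operators $H$ as in Lemma 2.3, with
$$P_j(s)=\frac1{j!}\,\xi_{j+1}\circ(\operatorname{ad}s)^j\in\mathfrak a_1^*.$$
By (1.3), $(\operatorname{ad}s)^j$ maps $\mathfrak a_1$ onto $\mathfrak a_{j+1}$ when $s\ne0$. By compactness, the first condition in (2.2) holds with $b_j=|\xi_{j+1}|$ and with $C_0$ independent of $\xi$.

Next we decompose the kernel. Fix $\varepsilon$ in $(0,1)$, a dyadic $R\ge2$ and $F$ in $\mathcal E_R$. Set $K=R^\varepsilon$, $k=F(\mathcal D)\kappa$ and $\mathfrak z=[\mathfrak g,\mathfrak g]$. Choose $\psi$ in $C_c^\infty(\mathfrak z^*)$, with $0\le\psi\le1$, equal to $1$ where $|\xi_j|\le1$ for all $j\ge2$. Define
$$\psi_T(\xi)=\psi(T\xi_2,\dots,T^{r-1}\xi_r),\qquad\omega_1=1-\psi_1,\qquad\omega_T=\psi_{T/2}-\psi_T\quad(T=2,4,\dots,R).$$
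Then $1=\psi_R+\sum_T\omega_T$, and the second condition in (2.2) holds wherever $\omega_T\neq0$. Since $\sum_j(j-1)\dim\mathfrak g_j=Q-d$, Lemma 2.1 with $\gamma$ close to $1/2$ gives
$$\|\omega_T(\mathbf Z)k\|_2\le CR^\varepsilon\,T^{-(Q-d)/2}\|F\|_2.\tag{3.3}$$
The same bound, with $T=R$, holds for $\psi_R(\mathbf Z)k$. So Schwarz's inequality gives
$$\|\psi_R(\mathbf Z)k\|_{L^1(B_{2R})}\le CR^{d/2+\varepsilon}\|F\|_2.\tag{3.4}$$

Now we locate the waves. Fix $T$, and put $f=\omega_T(\mathbf Z)\kappa$ and $v(t)=\cos(t\mathcal D)f$, where $|t|\le R$. Call a function *negligible* on a set if its $L^2$ norm there is at most $C_{N,\varepsilon}R^{-N}$ for every $N$, uniformly in the remaining parameters.

Since $\omega_T(\mathbf Z)$ acts only in $y$, the function $f$ is supported in $\{|s|\le1\}$, and $v(t)$ is supported in $\{|s|\le2R\}$. Apply Lemma 2.3 for each $\xi$ and use Plancherel's theorem. As $\|\mathcal L^Nf\|_2\le\|\mathcal L^N\kappa\|_2$, we find that $v(t)$ is negligible outside
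$$S=\{|s|\le W\},\qquad W=CK^2T.$$

Let $\zeta$ be a coordinate of $y_j$ divided by $CRW^{j-1}$, with $C$ large. By (3.2), $|\nabla\zeta|\le1/R$ on $S$, and $|\nabla\zeta|\le(2R)^r$ on the support of $v(t)$. Each derivative of $\omega_T$ in $\xi_j$ costs at most a factor $CT^{j-1}$, so
$$\||y_j|^Nf\|_2\le C_NT^{(j-1)N}.$$
Hence $f$ is negligible on $\{|\zeta|\ge1\}$. By Lemma 2.4, $v(t)$ is negligible outside the box
$$E=\{|s|\le W,\ \ |y_j|\le CRW^{j-1}\ \ \forall j\}.$$
Because $T\le R$,
$$|E|\le CW^nR^{d-n}W^{Q-d}\le CK^{2Q}R^d\,T^{Q-d}.\tag{3.5}$$

Finally, by (2.1), $\omega_T(\mathbf Z)k=(2\pi)^{-1}\int\widehat F(t)v(t)\,dt$. Schwarz's inequality on $E$ and on $B_{2R}\setminus E$ gives
$$\|\omega_T(\mathbf Z)k\|_{L^1(B_{2R})}\le|E|^{1/2}\|\omega_T(\mathbf Z)k\|_2+C_NR^{-N}\|F\|_2.\tag{3.6}$$
The powers of $T$ coming from (3.3) and (3.5) cancel, and the right hand side is at most $CR^{d/2+(Q+1)\varepsilon}\|F\|_2$. We sum over the $1+\log_2R$ values of $T$ and add (3.4). Since $k$ is supported in $B_{2R}$ and $\varepsilon$ is arbitrary, (3.1) follows. ∎

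## 4. Spectral multipliers on the Cartan group

The Cartan group is the free nilpotent group of step three on two generators. By freeness, all its sub-Laplacians are equivalent under automorphisms. We realise it on $\mathbb R^2_x\times\mathbb R_z\times\mathbb R^2_y$, with
$$X_1=\partial_{x_1}-\frac{x_2}2\partial_z-\frac{|x|^2}2\partial_{y_2},\qquad X_2=\partial_{x_2}+\frac{x_1}2\partial_z+\frac{|x|^2}2\partial_{y_1}.$$
The centre $\mathfrak z$ is spanned by $\partial_{y_1}$ and $\partial_{y_2}$.

Given an angle $\theta$, put $e=(\cos\theta,\sin\theta)$ and $e^\perp=(-\sin\theta,\cos\theta)$. The *$\theta$-coordinates*
$$s=x\cdot e,\quad u_1=x\cdot e^\perp,\quad u_2=z+\frac{su_1}2,\quad u_3=y\cdot e-\frac{u_1^3}6,\quad u_4=y\cdot e^\perp+\frac{s^3}6+\frac{su_1^2}2$$
have Jacobian $1$. In them the frame $X_1,X_2$, rotated through $\theta$, becomes
$$\partial_s,\qquad\partial_{u_1}+s\,\partial_{u_2}+\tfrac12s^2\,\partial_{u_3}+su_1\,\partial_{u_4}.\tag{4.1}$$

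Take the Fourier transform in $y$, and write the dual variable as $\mu=ae$ with $a>0$. For fixed $\mu$, pass to the variables $(s,u_1,u_2)$, multiply by $e^{iau_1^3/6}$, and take the Fourier transform in $(u_1,u_2)$. By (4.1), this represents $\mathcal L$ as the direct integral of the operators
$$-\partial_s^2+(\xi+\eta s+as^2/2)^2=-\partial_s^2+\bigl(a(s+\sigma)^2/2+b\bigr)^2,\tag{4.2}$$
where $\xi=b+a\sigma^2/2$ and $\eta=a\sigma$. Note that
$$\xi u_1+\eta u_2+au_3=bu_1+a\Omega,\qquad\Omega=u_3+\sigma u_2+\sigma^2u_1/2 .$$
Let $\Lambda(a,b)$ be the lowest eigenvalue of $-\partial_s^2+(as^2/2+b)^2$, and let $\phi_{a,b}$ be its positive normalised eigenfunction.

**Lemma 4.1.** *The function $\Lambda$ is real analytic, and $(a,b)\mapsto\phi_{a,b}$ is smooth with values in $\mathcal S(\mathbb R)$. At some point both $\partial_b\Lambda$ and $\det\operatorname{Hess}\Lambda$ are nonzero.*

*Proof.* The eigenvalue is simple, so $\Lambda$ and $\phi_{a,b}\in L^2$ depend analytically on $(a,b)$ [K, Ch. VII]. An $L^2$ solution of the inhomogeneous eigenvalue equation with Schwartz right hand side is a Schwartz function, with locally uniform bounds. Differentiating the equation repeatedly therefore gives smoothness in $\mathcal S(\mathbb R)$.

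By scaling, $\Lambda(a,b)=a^{2/3}L(a^{-1/3}b)$. The function $L$ is positive, and it tends to infinity at $\pm\infty$ (see [Mo]). A computation gives
$$9\det\operatorname{Hess}\Lambda(1,b)=2L''\,(bL'-L)-(L')^2 .$$
At a minimum point of $L$, the derivative $L'$ vanishes to some finite order $l\ge1$. The two terms on the right then vanish to the different orders $l-1$ and $2l$. So any nearby $b$ other than the minimum point has the required properties. ∎

**Theorem 4.2.** *Let $\mathcal L$ be a sub-Laplacian on the Cartan group.*

*(i) If $J>3$, then $\|m(\mathcal D)\|_{L^1\to L^{1,\infty}}\le C\|m\|_{\mathrm{Horm}(J)}$, and (1.1) holds for $1<p<\infty$.*

*(ii) If (1.1) holds for some $p$ in $(1,2)$, then $J\ge6(1/p-1/2)$.*

*Consequently $\varsigma(\mathcal L)=3$.*

*Proof.* To prove (i), we verify (3.1) with $\delta=3$. We keep the notation of the proof of Theorem 3.3, except that $\mathfrak z$ is now the centre and $\psi_T(\mu)=\psi(T^2\mu)$, where $\psi=1$ on the unit disc. Lemma 2.1 gives
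$$\|\omega_T(\mathbf Z)k\|_2\le CR^\varepsilon T^{-2}\|F\|_2,\qquad\|\psi_R(\mathbf Z)k\|_{L^1(B_{2R})}\le CR^{5}R^{\varepsilon-2}\|F\|_2.\tag{4.3}$$

The direction of confinement now depends on $\mu$, so we decompose further. Take $8R/T$ equally spaced angles $\theta_i$. Let $\{\chi_i\}$ be a smooth partition of unity on the circle, adapted to the arcs $|\theta-\theta_i|\le T/R$, and set $\omega_{T,i}(\mu)=\omega_T(\mu)\chi_i(\arg\mu)$. Since $|\mu|\ge T^{-2}$ on its support,
$$|\partial^\alpha\omega_{T,i}|\le C_\alpha(RT)^{|\alpha|}.$$

Put $f=\omega_{T,i}(\mathbf Z)\kappa$ and $v(t)=\cos(t\mathcal D)f$, where $|t|\le R$. Then $f$ is supported in $\{|x|\le1,\ |z|\le C\}$ and satisfies $\||y|^Nf\|_2\le C_N(RT)^N$. The wave $v(t)$ is supported in $\{|x|\le2R\}$.

For each $\mu$ in the support of $\omega_{T,i}$, Lemma 2.3 applies to (4.2), because $aT^2\ge1$. On $\{|x|\le2R\}$ the functions $s$ associated with $\arg\mu$ and with $\theta_i$ differ by at most $2T$. Hence, in the $\theta_i$-coordinates, $v(t)$ is negligible outside
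$$S=\{|s|\le W,\ |u_1|\le2R\},\qquad W=CK^2T.$$

Let $\zeta$ be one of the functions
$$\frac{u_2}{RW},\qquad\frac{u_3}{RW^2},\qquad\frac{u_4}{2R^2W}.$$
By (4.1), $|\nabla\zeta|\le1/R$ on $S$, and $|\nabla\zeta|\le CR$ on the support of $v(t)$. Moreover $\|\zeta^Nf\|_2\le C_NK^{-N}$. By Lemma 2.4, $v(t)$ is negligible outside a box of measure at most $CR^5W^5$.

We now use (3.6) for each $i$. Since $\sum\chi_i^2\le1$, Schwarz's inequality in $i$ and (4.3) give
$$\begin{aligned}\|\omega_T(\mathbf Z)k\|_{L^1(B_{2R})}&\le C(R^5W^5)^{1/2}(R/T)^{1/2}\|\omega_T(\mathbf Z)k\|_2+C\|F\|_2\\&\le CR^{3+6\varepsilon}\|F\|_2 .\end{aligned}$$
Summation over $T$ proves (i).

We turn to (ii). By Lemma 4.1 there is a nonzero function $A(a,b,\sigma)$ in $C_c^\infty(\{a>0\})$ on whose support $\partial_b\Lambda$ and $\det\operatorname{Hess}\Lambda$ do not vanish. Define
$$f_t(g)=\int e^{i\Xi}\,\phi_{a,b}(s+\sigma)\,A\;da\,db\,d\sigma\,d\theta,\qquad\Xi=t\Lambda(a,b)+bu_1+a\Omega.$$
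Here $\theta$ runs over the circle, and $s,u_j$ are the $\theta$-coordinates of $g$.

The Fourier transform of $f_0$ in $y$ is a smooth compactly supported function of $\mu$ with values in $\mathcal S(\mathbb R^3)$. So $f_0$ is a Schwartz function. In each fibre of the decomposition (4.2), $f_0$ is a multiple of the ground state. Hence $\|f_t\|_2=\|f_0\|_2>0$, and $f_t=m_t(\mathcal D)f_0$, where $m_t(\lambda)=\chi(|\lambda|)e^{it\lambda^2}$ for a suitable $\chi$ in $C_c^\infty(0,\infty)$.

We claim that, for large $t$,
$$\|f_t\|_\infty\le Ct^{-3}.\tag{4.4}$$
Given this, the inequality $\|f_t\|_2^2\le\|f_t\|_\infty^{2-p}\|f_t\|_p^p$ yields $\|f_t\|_p\ge C^{-1}t^{6(1/p-1/2)}$. Since $\|m_t\|_{\mathrm{Horm}(J)}\le Ct^J$, (ii) follows.

To prove (4.4), insert a smooth cutoff to $|s|\le t^{1/4}$. The error is $O(t^{-N})$. If $|x|\notin[t/C,Ct]$ with $C$ large, then $|\partial_b\Xi|=|t\,\partial_b\Lambda+u_1|\ge t/C$, and integration by parts in $b$ gives $O(t^{-N})$.

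Assume therefore that $|x|$ is comparable to $t$. Then $\theta$ is restricted to two short arcs, which we treat separately. After rotating $x$ and $y$, we may assume that the arc is centred at $0$ and that $x=(0,\varrho)$, with $\varrho=\pm|x|$. Thus $s=\varrho\sin\theta$ and $u_1=\varrho\cos\theta$. Take $s$ as the variable of integration, so that $d\theta=ds/|u_1|$. From $u_1^3=u_1(\varrho^2-s^2)$ we obtain
$$\Omega=u_1\bigl(c_0+q(s,\sigma)\bigr)+c_1s+c_2\sigma,\qquad q=\frac{s^2}6+\frac{s\sigma}2+\frac{\sigma^2}2,$$
where $c_0=y_1/\varrho-\varrho^2/6$, $c_1=y_2/\varrho$ and $c_2=z$. The form $q$ is positive definite.

Suppose first that $|c_0|\ge t$. The field $\mathcal V=a\partial_a-s\partial_s-\sigma\partial_\sigma$ annihilates $a(c_1s+c_2\sigma)$. Hence
$$\mathcal V\Xi=ac_0\varrho^2/u_1+O(t^{3/2}),\qquad\mathcal V^l\Xi=O(|c_0|t)\quad(l\ge1).$$
So $|\mathcal V\Xi|\ge|c_0|t/C\ge t^2/C$, and two integrations by parts along $\mathcal V$ give $O(t^{-4})$.

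Suppose next that $|c_0|<t$. Write
$$\Xi=t\Lambda+\varrho(b+ac_0)+a(\varrho q+c_1s+c_2\sigma)+(u_1-\varrho)(b+ac_0+aq).$$
Since $u_1-\varrho=-s^2/(u_1+\varrho)$, the last term and each of its derivatives are $O(1+s^4)$. We absorb it into the amplitude. The amplitude is then $|\varrho|^{-1}\mathcal A(a,b,s,\sigma)$, where $\mathcal A$ stays in a bounded subset of $\mathcal S(\mathbb R^4)$.

Complete the square: with $\mathbf s=(s,\sigma)$, we have $\varrho q+c_1s+c_2\sigma=\varrho\,q(\mathbf s-\mathbf s_0)+c_3$. The formula for the Fourier transform of a Gaussian gives
$$\int e^{ia\varrho\,q(\mathbf s-\mathbf s_0)}\mathcal A\,d\mathbf s=\frac{\mathrm{const}}{a\varrho}\int e^{i\mathbf s_0\cdot\mathbf k-iq^*(\mathbf k)/(a\varrho)}\,\widehat{\mathcal A}(a,b,\mathbf k)\,d\mathbf k,$$
where $q^*$ is a fixed quadratic form. The last integral is bounded in $C_c^\infty$ as a function of $(a,b)$, uniformly in $\mathbf s_0$.

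What remains is $\varrho^{-2}$ times an integral in $(a,b)$ whose phase is $t\Lambda$ plus a linear function. Since $\operatorname{Hess}\Lambda$ is nondegenerate, that integral is $O(t^{-1})$, uniformly in the linear function. This proves (4.4). ∎

**Corollary 4.3.** *Let $\mathcal L$ be a sub-Laplacian on a stratified group with $d\le5$. Then $\varsigma(\mathcal L)=3$ if the group is the Cartan group, and $\varsigma(\mathcal L)=d/2$ otherwise.*

*Proof.* The abelian case is classical, and step two is covered by [MM1] and (1.2). The remaining groups are the Engel group, its product with $\mathbb R$, the model filiform group of step four, and the Cartan group [LT]. The first three have an abelian ideal of codimension one. ∎

## 5. The wave equation on the Engel group

Deleting $u_4$ from (4.1) gives the Engel group, with
$$\mathcal L=-\partial_s^2-\bigl(\partial_{u_1}+s\,\partial_{u_2}+\tfrac12s^2\partial_{u_3}\bigr)^2 .$$
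We shall see that the second term of the Bohr–Sommerfeld rule, which vanishes for the harmonic oscillator, disperses the wave front at large times.

Put $V=(as^2/2+b)^2$. Let $\lambda_0^2<\lambda_1^2<\cdots$ be the eigenvalues of $-h^2\partial_s^2+V$, with $\lambda_j>0$ and real normalised eigenfunctions $\phi_j$. Set $\tau_j=h(j+1/2)$. For $a>0$ and $|b|<\lambda$ define
$$S_0=2\int_{V<\lambda^2}\sqrt{\lambda^2-V}\,ds,\qquad S_2=-\frac1{24\lambda}\,\partial_\lambda\int_{V<\lambda^2}\frac{V''\,ds}{\sqrt{\lambda^2-V}} .$$
Let $\lambda=\ell_0(\tau,a,b)$ solve $S_0=2\pi\tau$, and let $\ell_2$ be the value of $-S_2/\partial_\lambda S_0$ at $\lambda=\ell_0$. The functions $\ell_0$ and $\ell_2$ are homogeneous in $(\tau,a,b)$ of degrees $1$ and $-1$, and $\partial_\tau\ell_0>0$.

When $a,b>0$, the potential is strictly convex. The Bohr–Sommerfeld rule to all orders [HR, CdV] then gives an expansion with smooth coefficients,
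$$\lambda_j\sim\ell_0(\tau_j,a,b)+h^2\ell_2(\tau_j,a,b)+\sum_{l\ge3}h^l\ell_l(\tau_j,a,b)\qquad(h\to0),\tag{5.1}$$
uniformly for $(\tau_j,a,b)$ in compact subsets of $(0,\infty)^3$. Uniformity in $(a,b)$ is also given by the explicit error bounds of [O, Ch. 11, §7]. These apply because $V$ is even: the eigenvalues are determined by a Dirichlet or Neumann condition at $0$, and $[0,\infty)$ contains a single, simple turning point.

**Lemma 5.1.** *There is $b_0>0$ such that $\ell_2$, $\partial_b\ell_0$ and $\det\operatorname{Hess}_{a,b}\ell_0$ are nonzero at $(1,1,b_0)$.*

*Proof.* By continuity it suffices to check this at $b=0$. There the integral in $S_2$ is a positive multiple of $\lambda^{1/2}$, so $\ell_2\ne0$.

A change of variable gives $S_0=a^{-1/2}\lambda^{3/2}I(b/\lambda)$, where
$$I(\beta)=2\sqrt2\,(1-\beta)\,g(\beta),\qquad g(\beta)=\int_0^1\Bigl(\frac{1-x}x\Bigr)^{1/2}\bigl(1+x+\beta(1-x)\bigr)^{1/2}dx .$$
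We have $0<g'(0)\le g(0)/2$ and $g''(0)<0$. So $I'(0)$ and $I''(0)$ are negative, and the same holds for $\Gamma=I^{2/3}$.

The function $\ell=\ell_0(1,a,b)$ satisfies $\ell\,\Gamma(b/\ell)=(2\pi)^{2/3}a^{1/3}$. Differentiating at $b=0$, we find
$$\ell_b=-\frac{\Gamma'(0)}{\Gamma(0)}>0,\qquad\ell_{aa}<0,\qquad\ell_{ab}=0,\qquad\ell_{bb}=-\frac{\Gamma''(0)}{\ell\,\Gamma(0)}>0.\qquad∎$$

**Lemma 5.2.** *There is $c>0$ such that, for small $h$ and for $(\tau_j,a,b)$ in a fixed neighbourhood of $(1,1,b_0)$, the following hold, with $\phi_j$ chosen continuously in $(a,b)$:*

*(i) $\partial^\alpha_{a,b}(\lambda_j-\ell_0-h^2\ell_2)=O(h^3)$ for all $\alpha$;*

*(ii) $|\partial_{s,a,b}^\alpha\phi_j|\le C_\alpha h^{-|\alpha|}$ for $|s|\le4c$;*

*(iii) $\int_{-c}^c\phi_j^2\,ds\ge C^{-1}$.*

*Proof.* Choose $c$ and the neighbourhood so that $\lambda_j^2-V\ge C^{-1}$ on $[-4c,4c]$. By (5.1), $\lambda_j^2$ is at distance at least $h/C$ from the rest of the spectrum. A small complex change of size $\epsilon$ in $(a,b)$ changes $V$ by at most $C\epsilon V$. By the Neumann series for the resolvent [K, Ch. VII, §4], $\lambda_j$ and $\phi_j$ therefore extend holomorphically to a complex ball of radius $h/C$ about each real $(a,b)$. On this ball $\lambda_j$ varies by $O(h)$ and $\|\phi_j\|_2\le C$.

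For such parameters put
$$e=h^2|\phi_j'|^2+\operatorname{Re}(\lambda_j^2-V)\,|\phi_j|^2.$$
On $[-4c,4c]$ we have $\operatorname{Im}(\lambda_j^2-V)=O(h)$, so the eigenvalue equation gives $|e'|\le Ce$. Thus $e$ is comparable to $e(0)$ on this interval. By Caccioppoli's inequality,
$$e(0)\le C\int_{-c/2}^{c/2}e\,ds\le C\int_{-c}^c|\phi_j|^2\,ds\le C.\tag{5.2}$$
So $\phi_j$ and $h\phi_j'$ are bounded on $[-4c,4c]$. Cauchy's estimates and the equation now give (ii).

Cauchy's estimates also give $\partial^\alpha\lambda_j=O(h^{-|\alpha|})$. Interpolate this with the $O(h^N)$ bound for the $N$th remainder in (5.1). The derivatives of order $l$ of that remainder are then $O(h^{N/2-l})$, and (i) follows on taking $N$ large.

For real parameters, $e'=-V'\phi_j^2$ on $\mathbb R$. Hence
$$2e(0)=\int|V'|\phi_j^2\,ds\ge C^{-1}\Bigl(1-\int_{-c}^c\phi_j^2\,ds\Bigr).$$
Together with (5.2), this proves (iii). ∎

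**Theorem 5.3.** *On the Engel group there are $\chi$ in $C_c^\infty(0,\infty)$ and arbitrarily large $R$ such that*
$$\|\chi(\mathcal D)e^{iR\mathcal D}\|_{1\to1}\ge C^{-1}R^{5/3}(\log R)^{-1/2}.$$
*Thus $\varsigma(\mathcal L)=d/2$, whereas $\varsigma_w(\mathcal L)\ge(d-1)/2+1/6$.*

*Proof.* Let $\chi$ and $A_0(a,b)$ be cutoffs with small supports, equal to $1$ near $\ell_0(1,1,b_0)$ and near $(1,b_0)$ respectively. Let $A_1(\sigma)$ be a cutoff supported in $[-2c,2c]$ and equal to $1$ on $[-c,c]$. Put $A=A_0A_1$.

Take $h$ small and $R$ in $[h^{-3},2h^{-3}]$. By dilation, the norm in the statement equals $\|k\|_1$, where $k$ is the kernel of $\chi(h\mathcal D)e^{iRh\mathcal D}$. Write the variable dual to $u$ as $h^{-1}(b+a\sigma^2/2,\,a\sigma,\,a)$, and multiply the partial Fourier transform of $k$ by $A/a$. This operation is convolution in $u$ with a function whose $L^1$ norm is independent of $h$. So $\|f\|_1\le C\|k\|_1$, where
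$$f=(2\pi h)^{-3}\sum_j\int e^{iR\lambda_j+i(bu_1+a\Omega)/h}\,\chi(\lambda_j)\,\phi_j(s+\sigma)\,\phi_j(\sigma)\,A\;da\,db\,d\sigma .$$
Only $O(h^{-1})$ indices contribute, and for these $\tau_j$ is close to $1$.

We evaluate $f$ at the points
$$s=\sigma_1-\sigma_0,\qquad u=Rh\,\bigl(v_2,\ -v_2\sigma_0,\ v_1+v_2\sigma_0^2/2\bigr).$$
Here $\sigma_0,\sigma_1\in[-c,c]$, and $v$ lies in a small fixed disc about $-\nabla_{a,b}\ell_0(1,1,b_0)$. The Jacobian of this parametrisation is $(Rh)^3|v_2|$, and $|v_2|\ge C^{-1}$ by Lemma 5.1. The $j$th phase becomes
$$R\,\bigl[\lambda_j(a,b)+av_1+bv_2+av_2(\sigma-\sigma_0)^2/2\bigr].$$

If the supports of $\chi$ and $A_0$ and the disc are small enough, then by Lemmas 5.1 and 5.2 (i) the bracket has exactly one critical point in a neighbourhood of the support of $A$. This point is uniformly nondegenerate, and is given by $\sigma=\sigma_0$ and $\nabla\lambda_j(a,b)=-v$. Let $\Theta_j(v)$ be the critical value.

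Apply the stationary phase expansion [Ho2, Thm 7.7.5] to high order. By Lemma 5.2 (ii), each successive term gains a factor $R^{-1}h^{-2}\le h$. After summation over $j$ we obtain
$$f=h^{-3}R^{-3/2}\bigl(\Sigma+O(1)\bigr),\qquad\Sigma=\sum_j\beta_j(v)\,\phi_j(\sigma_0)\,\phi_j(\sigma_1)\,e^{iR\Theta_j(v)}.\tag{5.3}$$
The eigenfunctions are taken at the critical $(a,b)$, which does not depend on $R$, $\sigma_0$ or $\sigma_1$. The coefficients $\beta_j$ are bounded and independent of $R$. If the disc is small enough, then $|\beta_j|\ge C^{-1}$ whenever $\tau_j$ lies in a fixed interval about $1$.

Next we compute $\Theta_j$. Let $(a_*,b_*)$ solve $\nabla_{a,b}\ell_0(1,a_*,b_*)=-v$. By homogeneity, $\ell_0(\tau,a,b)+av_1+bv_2$ is critical at $\tau(a_*,b_*)$. Euler's identity and Lemma 5.2 (i) then give
$$\Theta_j=\theta_0\,\tau_j+h^2\theta_2\,\tau_j^{-1}+O(h^3),\tag{5.4}$$
where $\theta_0=\partial_\tau\ell_0(1,a_*,b_*)$ and $\theta_2=\ell_2(1,a_*,b_*)$ are bounded away from zero.

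Keep $h$ fixed, and let $\mathbb E$ denote the average over $R$, $\sigma_0$, $\sigma_1$ and $v$. By (5.4), the $\Theta_j$ are at least $h/C$ apart. Hence the off-diagonal terms contribute $O(1)$ to $\mathbb E|\Sigma|^2$, and Lemma 5.2 (iii) gives
$$\mathbb E|\Sigma|^2\ge C^{-1}h^{-1}.$$

For the fourth moment, majorise $\mathbf 1_{[1,2]}(h^3R)$ by $w(h^3R)$, where $w\ge0$ is integrable and $\widehat w$ is supported in $[-1,1]$. The coefficients of $\Sigma$ are bounded. So the average of $|\Sigma|^4$ in $R$ is at most $C$ times the number of quadruples with
$$|\Theta_{j_1}+\Theta_{j_2}-\Theta_{j_3}-\Theta_{j_4}|\le h^3.$$
By (5.4), such a quadruple satisfies $j_1+j_2=j_3+j_4$. In that case
$$\frac1{\tau_{j_1}}+\frac1{\tau_{j_2}}-\frac1{\tau_{j_3}}-\frac1{\tau_{j_4}}=\frac{\tau_{j_1}+\tau_{j_2}}{\tau_{j_1}\tau_{j_2}\tau_{j_3}\tau_{j_4}}\;h^2\,(j_1-j_3)(j_1-j_4).$$
So (5.4) also forces $|(j_1-j_3)(j_1-j_4)|\le C/h$. There are $O(h^{-2}\log(1/h))$ such quadruples. By Hölder's inequality,
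$$\mathbb E|\Sigma|\ge\frac{(\mathbb E|\Sigma|^2)^{3/2}}{(\mathbb E|\Sigma|^4)^{1/2}}\ge C^{-1}\bigl(h\log(1/h)\bigr)^{-1/2}.$$
This dominates the error in (5.3). Therefore, for some $R$ in $[h^{-3},2h^{-3}]$,
$$\|f\|_1\ge C^{-1}(Rh)^3\,h^{-3}R^{-3/2}\bigl(h\log(1/h)\bigr)^{-1/2}\ge C^{-1}R^{5/3}(\log R)^{-1/2}.$$
Letting $h\to0$ proves the lower bound. The equality $\varsigma(\mathcal L)=2$ is the theorem of [HY], and is also a case of Theorem 3.3. ∎
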